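\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\Norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Almost sharp fronts for SQG]{Smooth almost sharp fronts with uniform lifespan\\ for the surface quasi-geostrophic equation}
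\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth patch solution of the inviscid surface quasi-geostrophic equation on $\R^2$ is a limit of smooth solutions throughout its interval of existence. Suppose that the patch exists on $[0,T]$, and replace its initial jump by a monotone transition layer of width $\delta$. For all small $\delta$ the resulting solution is smooth on $[0,T]$, although its gradient has size $\delta^{-1}$. It equals the patch outside a layer of width $O(\delta)$. To leading order, this width is constant along the boundary and inversely proportional to the perimeter. For general monotone layers we prove a lifespan independent of $\delta$ and identify the limiting dynamics. No analyticity is assumed.
\end{abstract}

\maketitle

\noindent{\bf MSC(2020):} 35Q35, 35B25, 76B47

\noindent{\bf Keywords:} Surface quasi-geostrophic equation, Almost sharp front, Patch, Uniform lifespan

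\section{Introduction}

\subsection{Background}

This paper concerns the inviscid surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:SQG}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(G*\theta),\qquad G(x)=\frac1{2\pi|x|},
\end{equation}
on $\R^2$, where $\nabla^\perp=(-\p_2,\p_1)$. It was proposed in \cite{CMT} as a model for the formation of temperature fronts. Smooth solutions exist locally in time \cite{CMT,Wu}, but there is no general global regularity theorem, and known long-lived examples are special; see the discussion in \cite{CFG}. For data with gradient of size $\delta^{-1}$, the lifespan given by the local theory tends to zero with $\delta$. Fronts have therefore been studied at two separate levels.

\medskip
\textbf{Sharp fronts.}
If $\theta$ is the indicator function of a domain, \eqref{eq:SQG} reduces to an equation for the boundary. Rodrigo \cite{Rodrigo} solved it locally in time for smooth periodic graphs, and Gancedo \cite{Gancedo} for closed curves in Sobolev spaces. Uniqueness was proved in \cite{CCG}. There are global rotating solutions \cite{CCGS16}, and there is numerical evidence of singularities \cite{CFMR}.

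\medskip
\textbf{Almost sharp fronts.}
These are solutions that pass from one constant value to another across a layer of width $\delta$ around a curve. C\'ordoba, Fefferman and Rodrigo \cite{CFR} showed that, as long as such a solution exists, the curve obeys the sharp front equation up to a small error. Fefferman, Luli and Rodrigo \cite{FLR} found a distinguished curve, the spine, for which the error is smaller. Fefferman and Rodrigo derived limit equations for the layer \cite{FR12}. They then constructed almost sharp fronts on a time interval independent of $\delta$, under analyticity assumptions \cite{FR15}. Khor and Rodrigo \cite{KR} studied related questions for more singular velocities, and the smooth rotating solutions of \cite{CCGS20} have a thin layer close to a circle. We know of no uniform lifespan for general fronts outside the analytic class, and of no result that reaches the whole lifespan of the sharp front.

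\medskip
\textbf{Strong shear.}
The tangential velocity changes by an amount of order one across the layer, so the layer carries a shear of size $\delta^{-1}$. A similar obstacle was recently overcome by Chen, Miao and Xie \cite{CMX}, in their proof of instantaneous loss of Sobolev regularity. They continue small perturbations of a strongly sheared radial state to a fixed time. To do so they absorb the shear into the coordinates, and commute the conjugated velocity operator with the angular derivative and a weighted radial derivative. Their result suggests that strong shear need not be an obstruction in the following problem.

\begin{question}
Do almost sharp fronts have a lifespan independent of their width when no analyticity is assumed? Do they persist for as long as the sharp front does?
\end{question}

For monotone layers around a closed curve we answer the first part affirmatively in general. We answer the second part affirmatively for layers of constant initial width.

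\subsection{Main results}

Let $\T=\R/2\pi\mathbb Z$. Let $\gamma\in C^\infty(\T\times[0,T];\R^2)$ be a family of embedded counterclockwise curves, parametrized with constant speed $|\p_s\gamma|=\ell(t)$. Thus the perimeter is $2\pi\ell(t)$. We write $\Omega(t)$ for the enclosed domain, $N=\ell^{-1}(\p_s\gamma)^\perp$ for the inward normal, and $\kappa$ for the curvature, so that $\p_sN=-\kappa\,\p_s\gamma$.

\begin{definition}[Smooth patch solution]
The family $\gamma$ is a smooth patch solution on $[0,T]$ if
\begin{equation}\label{eq:patch}
\p_t\gamma(s,t)\cdot N(s,t)=\int_\T G\bigl(\gamma(s,t)-\gamma(s',t)\bigr)\bigl(\p_s\gamma(s,t)-\p_s\gamma(s',t)\bigr)\cdot N(s,t)\dd s'.
\end{equation}
\end{definition}

Throughout the paper we fix such a solution, and a function $F\in C^\infty(\R)$ with
\begin{equation}\label{eq:F}
F=0\text{ on }(-\infty,-1],\quad F=1\text{ on }[1,\infty),\quad \mu:=F'>0\text{ on }(-1,1),\quad \int\xi\,\mu(\xi)\dd\xi=0.
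\end{equation}
Let $d_t$ be the signed distance to $\p\Omega(t)$, positive inside.

\begin{theorem}[Desingularization of patches]\label{thm:main}
There are $\delta_0,C>0$ such that, for $0<\delta\le\delta_0$, the solution $\theta_\delta$ of \eqref{eq:SQG} with
\[
\theta_\delta(x,0)=F\bigl(d_0(x)/\delta\bigr)
\]
is smooth on $\R^2\times[0,T]$ and satisfies $\theta_\delta(x,t)=\mathbf 1_{\Omega(t)}(x)$ whenever $|d_t(x)|\ge C\delta$. For every $j\ge0$ and $R>0$,
\begin{equation}\label{eq:main}
\lim_{\delta\to0}\ \sup_{0\le t\le T}\Bigl\lVert\theta_\delta\bigl(\gamma(s,t)+\delta rN(s,t),t\bigr)-F\Bigl(\frac{\ell(t)}{\ell(0)}r\Bigr)\Bigr\rVert_{C^j_{s,r}(\T\times[-R,R])}=0.
\end{equation}
In particular, $\Norm{\nabla\theta_\delta(t)}_\infty/\Norm{\nabla\theta_\delta(0)}_\infty\to\ell(t)/\ell(0)$ uniformly on $[0,T]$.
\end{theorem}

To describe general layers we use the tubular coordinates
\begin{equation}\label{eq:X}
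X(s,n,t):=\gamma(s,t)+rN(s,t),\qquad n=\ell\,\bigl(r-\tfrac12\kappa r^2\bigr),\qquad |n|\le n_0.
\end{equation}
Here $r$ is the small root, and $n_0>0$ is so small that each $X(\cdot,\cdot,t)$ is a diffeomorphism onto its image. Set $I=[-1,1]$ and $\cA=\T\times I$. For a function $a(s,\xi)$ on $\cA$, put
\[
\bar a(s):=\int_I a(s,\xi)\mu(\xi)\dd\xi,\qquad \tilde a:=a-\bar a.
\]

\begin{definition}[Front solution]
Let $a\in C^\infty(\cA)$ satisfy $\p_\xi a>0$ and $\delta\Norm a_\infty<n_0$. Let $\Omega_\xi$ be the domain enclosed by $s\mapsto X(s,\delta a(s,\xi),t)$. The \emph{front with profile $a$} at time $t$ is
\begin{equation}\label{eq:front}
\theta=\int_I\mathbf 1_{\Omega_\xi}\,\mu(\xi)\dd\xi\in C_c^\infty(\R^2).
\end{equation}
It equals $F(\xi)$ on $\p\Omega_\xi$, vanishes outside $\Omega_{-1}$, and equals $1$ in $\Omega_1$. A smooth solution of \eqref{eq:SQG} is a \emph{front solution} on a time interval if it has this form at each time, with a profile that is smooth in $(s,\xi,t)$.
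\end{definition}

The limit equation for the profile is
\begin{equation}\label{eq:limit}
\p_tA=\p_s\cB[A],\qquad \cB[A](s,\xi):=\frac1{\pi\ell(t)}\int_I\phi\bigl(A(s,\xi')-A(s,\xi)\bigr)\mu(\xi')\dd\xi',
\end{equation}
where $\phi(y)=y\log|y|-y$. A solution of \eqref{eq:limit} is called \emph{regular} if it is $C^1$ in time with values in $C^\infty(\cA)$ and $\p_\xi A>0$.

\begin{theorem}[General monotone layers]\label{thm:general}
Let $a_0^\delta\to A_0$ in $C^\infty(\cA)$ as $\delta\to0$, with $\p_\xi A_0>0$. Let $\theta_\delta$ solve \eqref{eq:SQG} with the front of profile $a_0^\delta$ as initial datum.
\begin{enumerate}
\item[(i)] There is $T_0\in(0,T]$, depending only on $\gamma$, $F$, $\Norm{A_0}_{H^{10}}$ and $\min\p_\xi A_0$, such that $\theta_\delta$ is a front solution on $[0,T_0]$ for all small $\delta$. Its profile $a^\delta$ is bounded in every $C^j(\cA)$, and $\p_\xi a^\delta$ is bounded below by a positive constant, uniformly in $\delta$ and $t$.
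\item[(ii)] Suppose also that $\bar A_0=0$. Then \eqref{eq:limit} has a unique regular solution $A$ on $[0,T_0]$ with $A(0)=A_0$. If $A$ is regular on $[0,T_1]$ for some $T_1\le T$, then the conclusions of \textup{(i)} hold on $[0,T_1]$, and for every $j$,
\begin{equation}\label{eq:convergence}
\lim_{\delta\to0}\ \sup_{0\le t\le T_1}\Norm{a^\delta(s-\tau_\delta(t),\xi,t)-A(s,\xi,t)}_{C^j(\cA)}=0.
\end{equation}
The shift $\tau_\delta$ is defined in \eqref{eq:shift} and satisfies $\tau_\delta'=|\log\delta|/(\pi\ell)+O(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The construction in \cite{FR15} uses analyticity and is local in time. In Theorem~\ref{thm:general}(i) the lifespan depends on only ten derivatives of the profile, which need not be small. In Theorem~\ref{thm:main} the time $T$ is limited only by the patch, and the datum is explicit. For the rotating patches of \cite{CCGS16}, for example, the lifespan of $\theta_\delta$ tends to infinity as $\delta\to0$. Equation \eqref{eq:limit} plays the role of the limit equations of \cite{FR12}, in level set variables.
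\end{remark}

\begin{remark}
By \eqref{eq:main}, the width of the layer does not record the local stretching of the boundary. Particles in the layer circulate with speed of order $|\log\delta|$, so they feel only the averaged stretching. We do not obtain a rate in \eqref{eq:main}, and our method does not cover non-monotone $F$.
\end{remark}

\subsection{Ideas of the proof}

Two points distinguish the present problem from that of \cite{CMX}.

\begin{enumerate}
\item[(i)] The shear is created by the unknown layer itself, and it acts for about $\delta^{-1}$ turnover times. Coordinates that follow particles would have derivatives of size $\delta^{-1}$. We use coordinates that follow level curves instead. The resulting commutator bounds are uniform in the shear strength, where those of \cite{CMX} grow polynomially.
\item[(ii)] After rescaling, the velocity operator loses a tangential derivative. For a monotone layer the offending term is symmetric with respect to $\mu(\xi)\dd\xi$, and the loss disappears from the energy estimate.
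\end{enumerate}

Level set variables, and the use of a monotonicity condition to avoid a loss of derivatives, are familiar from the hydrostatic Euler equations \cite{Brenier,Grenier,MW}. The constant speed parametrization is the device of \cite{Gancedo}. The argument has three steps.

\smallskip
\noindent{\bf Step 1. Adapted coordinates.}
The profile solves exactly
\[
\p_ta=\p_s\bigl(c_\delta a-k_0*\bar a+\cF[a]\bigr),\qquad c_\delta\simeq|\log\delta|.
\]
The first two terms have constant coefficients in $(s,\xi)$. They contain everything that diverges as $\delta\to0$.

\smallskip
\noindent{\bf Step 2. Commutators and continuation.}
The derivatives $\p_s$ and $\p_\xi=\delta(\p_\xi a)\p_n$ resemble the angular and weighted radial derivatives of \cite{CMX}. Their commutators with $\cF$ have kernels with a majorant whose $L^1$ norm is bounded independently of $\delta$. Since $\mu$ degenerates at the edges of the layer, we use the weight $\mu$ only at top order. This gives Theorem~\ref{thm:general}(i).

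\smallskip
\noindent{\bf Step 3. The limit.}
The mean $\bar a$ tends to zero, which is a qualitative form of the spine estimate of \cite{FLR}. In a frame moving with speed $c_\delta+O(1)$, the geometry of the patch averages out and $\tilde a$ converges to a solution of \eqref{eq:limit}. This is a compactness argument of the kind used for singular hyperbolic limits \cite{Schochet}. Profiles independent of $s$ are steady for \eqref{eq:limit}, and Theorem~\ref{thm:main} follows.

\subsection{Notation}

We put $p\times q=p^\perp\cdot q$, and $\psi[D]=G*\mathbf 1_D$ for a domain $D$. Points of $\cA$ are written $z=(s,\xi)$, and increments are written
\[
\zeta=(\sigma,\eta)\in[-\pi,\pi]\times[-2,2],\qquad D_\zeta f(z):=f(z+\zeta)-f(z).
\]
Integrals in $\sigma$ or $\zeta$ run over these ranges. An integrand containing $\mu(\xi+\eta)$ or its derivatives is zero when $\xi+\eta\notin I$. Norms are taken on $\cA$ unless indicated, and
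\[
\langle f,g\rangle_\mu:=\int_\cA fg\,\mu(\xi)\dd z,\qquad\Norm f_\mu^2:=\langle f,f\rangle_\mu.
\]
Constants may depend on $\gamma$, $F$, the number of derivatives and the bound $M$ introduced below. They never depend on $\delta$ or $t$. We often omit $t$.

\subsection{Organization}

Section~\ref{sec:prelim} contains preliminary facts. Section~\ref{sec:coord} derives the equation for the profile and proves the commutator estimates. Theorem~\ref{thm:general}(i) is proved in Section~\ref{sec:uniform}, and the remaining results in Section~\ref{sec:limit}. Appendix~\ref{app} treats the stream function of a domain on its boundary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic facts}

We use the standard local theory \cite{CMT,Wu} in the following form.

\begin{lemma}\label{lem:local}
For $\theta_0\in C_c^\infty(\R^2)$, equation \eqref{eq:SQG} has a unique smooth compactly supported solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\Norm{\theta(t)}_{H^3(\R^2)}$ is unbounded on this interval.
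\end{lemma}

Since $0\le\mu(\xi+h)\le\mu(\xi)+h\mu'(\xi)+\frac12h^2\Norm{\mu''}_\infty$ for all real $h$, we have Glaeser's inequality $|\mu'|^2\le2\Norm{\mu''}_\infty\mu$. Hence
\begin{equation}\label{eq:glaeser}
\mu+|\mu'|\le C\sqrt\mu .
\end{equation}

\subsection{The moving tubular coordinates}

From \eqref{eq:X} we find $\p_sX=(1-\kappa r)\p_s\gamma+(\p_sr)N$ and $\p_nX=(\p_nr)N$. Thus
\begin{equation}\label{eq:jac}
\p_sX\times\p_nX=1,\qquad \p_sX|_{n=0}=\p_s\gamma,\qquad\p_nX|_{n=0}=\ell^{-1}N.
\end{equation}
Let $D_n$ be the domain enclosed by $X(\T,n,t)$, so that $D_0=\Omega(t)$.

\begin{lemma}\label{lem:frame}
There are smooth functions $g,v$ on $\T\times[-n_0,n_0]\times[0,T]$ such that
\[
\p_sg=\p_sX\times\p_tX,\qquad\p_ng=\p_nX\times\p_tX,\qquad\psi[D_n]\bigl(X(s,n)\bigr)-g(s,n)=n\,v(s,n).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:boundary}, the function $P(s,n):=\psi[D_n](X(s,n))$ is smooth in $(s,n,t)$, and \eqref{eq:patch} is equivalent to $\p_s\gamma\times\p_t\gamma=\p_sP(s,0)$. Set
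\[
g(s,n):=P(s,0)+\int_0^n(\p_nX\times\p_tX)(s,n')\dd n'.
\]
The formula for $\p_sg$ follows from
\[
\p_n(\p_sX\times\p_tX)-\p_s(\p_nX\times\p_tX)=\p_t(\p_sX\times\p_nX)=0.
\]
Finally $P-g$ vanishes at $n=0$, so $v:=(P-g)/n$ is smooth.
\end{proof}

\section{Coordinates adapted to the front}\label{sec:coord}

\subsection{The equation for the profile}

Define the conjugated kernel and its flat model by
\begin{align*}
k(s,\sigma,\nu,y)&:=G\bigl(X(s,\delta\nu)-X(s+\sigma,\delta\nu+\delta y)\bigr),\\
k_\flat(\sigma,y)&:=\frac1{2\pi}\bigl(\ell^2\sigma^2+\ell^{-2}\delta^2y^2\bigr)^{-1/2}.
\end{align*}
Let $k_0(\sigma):=k_\flat(\sigma,1)$, regarded as an even function on $\T$. We record that
\begin{equation}\label{eq:arsinh}
\int k_\flat(\sigma,y)\dd\sigma=\frac1{\pi\ell}\arsinh\frac{\pi\ell^2}{\delta|y|},\qquad c_\delta(t):=\int k_0\dd\sigma=\frac{|\log\delta|}{\pi\ell}+O(1).
\end{equation}
Set
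\begin{align}
\Phi(s,\sigma,\nu,y)&:=\int_0^y\bigl(k(s,\sigma,\nu,y')-k_0(\sigma)\bigr)\dd y',\notag\\
\cN[a](z)&:=\int\mu(\xi+\eta)\,\Phi\bigl(s,\sigma,a(z),D_\zeta a(z)\bigr)\dd\zeta,\label{eq:N}\\
\cF[a]&:=a\,v(s,\delta a)-\cN[a].\notag
\end{align}

\begin{proposition}\label{prop:equation}
The profile of a front solution satisfies
\begin{equation}\label{eq:a}
\p_ta=\p_s\bigl(c_\delta a-k_0*\bar a+\cF\bigr),\qquad\cF=\cF[a].
\end{equation}
Consequently,
\begin{equation}\label{eq:split}
\p_t\bar a=\p_s\bigl(c_\delta\bar a-k_0*\bar a+\bar\cF\bigr),\qquad\p_t\tilde a=\p_s\bigl(c_\delta\tilde a+\cF-\bar\cF\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $Y(z):=X(s,\delta a(z))$ and $\Psi:=G*\theta$. For $|\xi|<1$ the curve $Y(\cdot,\xi)$ is the level set $\{\theta=F(\xi)\}$, so it moves with the fluid. By continuity the same holds for $\xi=\pm1$. Therefore
\[
\p_sY\times\p_tY=\p_sY\times\nabla^\perp\Psi(Y)=\p_s[\Psi(Y)].
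\]
By \eqref{eq:jac} and Lemma~\ref{lem:frame}, the left side equals $\delta\p_ta+\p_s[g(s,\delta a)]$. Hence
\begin{equation}\label{eq:kinematic}
\delta\,\p_ta=\p_s\bigl[\Psi(Y)-g(s,\delta a)\bigr].
\end{equation}

Fix $z$ and let $n=\delta a(z)$. We compare $\Omega_{\xi'}$ with $D_n$, whose boundary passes through $Y(z)$. Since $X$ preserves area and $n$ increases inward,
\[
\psi[\Omega_{\xi'}](Y(z))=\psi[D_n](Y(z))-\int_\T\int_n^{\delta a(s',\xi')}G\bigl(Y(z)-X(s',n')\bigr)\dd n'\dd s'.
\]
Integrate against $\mu(\xi')\dd\xi'$, and use \eqref{eq:front} and Lemma~\ref{lem:frame}. This gives
\[
\frac{\Psi(Y)-g(s,\delta a)}\delta=a\,v(s,\delta a)-\int\mu(\xi+\eta)\int_0^{D_\zeta a}k(s,\sigma,a,y)\dd y\dd\zeta .
\]
Write $k=k_0+(k-k_0)$. The first part contributes $c_\delta a-k_0*\bar a$, and the second contributes $-\cN[a]$. Now \eqref{eq:kinematic} is \eqref{eq:a}. Averaging in $\xi$ against $\mu$ gives \eqref{eq:split}.
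\end{proof}

\subsection{Kernel bounds}

From now on $M\ge1$ and $0<\delta\le\delta_M:=\min\{\frac12,\frac{n_0}{2M}\}$. Put $\rho_y:=(\sigma^2+\delta^2y^2)^{1/2}$ and
\[
\cW(\zeta):=1+\frac{\delta^{1/2}}{|\sigma\eta|^{1/2}\rho_1}+\frac{\delta|\eta|}{\rho_\eta^2}.
\]
The substitutions $\sigma=\delta\sigma'$ in the second term and $\sigma=\delta|\eta|\sigma'$ in the third show that
\begin{equation}\label{eq:W}
\int\cW(\zeta)\dd\zeta\le C.
\end{equation}

\begin{lemma}\label{lem:kernel}
For $|\nu|\le M$ and $|\nu+y|\le M$,
\begin{equation}\label{eq:kflat}
|k-k_\flat|\le C\Bigl(1+\frac\delta{\rho_y}\Bigr),\qquad|k_\flat-k_0|\le\frac{C\delta}{\rho_y\rho_1}.
\end{equation}
If $\Norm a_{C^1}\le M$ and $\p_\xi a\ge M^{-1}$, then for all $i,j,l\ge0$ and $z,z+\zeta\in\cA$,
\begin{equation}\label{eq:Phi}
\bigl|(\p_s^i\p_\nu^j\p_y^l\Phi)\bigl(s,\sigma,a(z),D_\zeta a(z)\bigr)\bigr|\le C\,\cW(\zeta)\,|\zeta|^{-\max\{l-1,0\}}.
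\end{equation}
\end{lemma}

\begin{proof}
Let $Q(s,n,\sigma,h):=|X(s+\sigma,n+h)-X(s,n)|^2$ and $\varrho^2:=\sigma^2+h^2$. Then $Q$ is smooth and comparable to $\varrho^2$. It vanishes to second order at $(\sigma,h)=0$ for every $(s,n)$, so
\[
|\p_s^i\p_n^j\p_h^lQ|\le C\varrho^{2-l}.
\]
By \eqref{eq:jac}, its quadratic part at $n=0$ is $Q_0=\ell^2\sigma^2+\ell^{-2}h^2$, which does not depend on $s$. Taylor's formula gives
\[
|Q-Q_0|+|\p_s^iQ|\le C(|n|+\varrho)\varrho^2,\qquad i\ge1.
\]
We have $k=(2\pi)^{-1}Q^{-1/2}$ with $n=\delta\nu$ and $h=\delta y$. The chain rule therefore yields
\begin{equation}\label{eq:kder}
|\p_s^i\p_\nu^j\p_y^lk|\le C\delta^{j+l}\rho_y^{-1-l}\quad(i,j,l\ge0),\qquad|k-k_\flat|+|\p_s^ik|\le C\Bigl(1+\frac\delta{\rho_y}\Bigr)\quad(i\ge1).
\end{equation}
Direct subtraction gives $|k_\flat-k_0|\le C\delta^2/(\rho_y\rho_1^2)$. Since $\delta\le\rho_1$, this proves \eqref{eq:kflat}. Using $\rho_1\le C$ and $\rho_y^2\ge\delta|\sigma y|$, we conclude that for all $i,j\ge0$,
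\begin{equation}\label{eq:kk0}
|\p_s^i\p_\nu^j(k-k_0)|\le C+\frac{C\delta}{\rho_y\rho_1}\le C+\frac{C\delta^{1/2}}{|\sigma y|^{1/2}\rho_1}.
\end{equation}
Integration in $y$ over a bounded interval proves \eqref{eq:Phi} for $l=0$.

For $y=D_\zeta a$ we have $|y|\ge M^{-1}|\eta|-M|\sigma|$, and hence $\rho_\eta\le C\rho_y$. The first inequality in \eqref{eq:kk0} and $\rho_\eta^2\ge\delta|\sigma\eta|$ then give the case $l=1$. For $l\ge2$, use \eqref{eq:kder} and $\delta|\zeta|\le\rho_\eta$ to obtain
\[
|\zeta|^{l-1}\,|\p_s^i\p_\nu^j\p_y^{l-1}k|\le C\frac{(\delta|\zeta|)^{l-1}}{\rho_\eta^l}\le C\frac{\delta|\zeta|}{\rho_\eta^2}\le C\Bigl(\frac\delta{\rho_\eta}+\frac{\delta|\eta|}{\rho_\eta^2}\Bigr)\le C\cW(\zeta).\qedhere
\]
\end{proof}

\subsection{Commutator estimates}

In this subsection, $\Phi$ and its partial derivatives are evaluated at $(s,\sigma,a(z),D_\zeta a(z))$. Define
\begin{align*}
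U(z)&:=v(s,\delta a)+\delta a\,\p_nv(s,\delta a)+\int\mu(\xi+\eta)(\p_y\Phi-\p_\nu\Phi)\dd\zeta,\\
\cK f(z)&:=\int\mu(\xi+\eta)\,\p_y\Phi\;f(z+\zeta)\dd\zeta .
\end{align*}

\begin{proposition}\label{prop:comm}
Let $m\ge10$ and $m_*:=\lfloor\frac{m+1}2\rfloor+1$. Suppose that $a\in C^\infty(\cA)$, $\Norm a_{C^{m_*}}\le M$ and $\p_\xi a\ge M^{-1}$. Then, for smooth $f$,
\begin{equation}\label{eq:UK}
\Norm U_\infty+\Norm{\p_sU}_\infty\le C,\qquad\Norm{\cK f}_{L^2}\le C\Norm f_\mu,\qquad|\langle f,\cK\p_sf\rangle_\mu|\le C\Norm f_\mu^2.
\end{equation}
For $|\alpha|\le m$ we have
\begin{equation}\label{eq:para}
\p^\alpha\p_s\cF[a]=U\p_s\p^\alpha a-\cK\p_s\p^\alpha a+R_\alpha,
\end{equation}
where
\begin{align}
\Norm{R_\alpha}_{L^2}&\le C\bigl(1+\Norm a_{H^{m-1}}\bigr),&&|\alpha|\le m-1,\label{eq:Rlow}\\
\Norm{R_\alpha}_\mu&\le C\Bigl(1+\Norm a_{H^{m-1}}+\sum_{|\lambda|=m}\Norm{\p^\lambda a}_\mu\Bigr),&&|\alpha|=m.\label{eq:Rtop}
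\end{align}
Moreover, for every $j$, the norm $\Norm{\cF[a]}_{C^j}$ is bounded in terms of $M$ and $\Norm a_{C^{j+1}}$.
\end{proposition}

\begin{proof}
We always differentiate in $z$ with $\zeta$ held fixed. The total derivative of $\p_y\Phi$ in $s$ is
\[
\frac{\mathrm d}{\mathrm ds}\p_y\Phi=\p_s\p_y\Phi+\p_\nu\p_y\Phi\;\p_sa+\p_y^2\Phi\;D_\zeta\p_sa .
\]
It is bounded by $C\cW$, by \eqref{eq:Phi} and $|D_\zeta\p_sa|\le C|\zeta|$. The same holds for $\p_\nu\Phi$. With \eqref{eq:W} and Minkowski's inequality, this proves the first two bounds in \eqref{eq:UK}.

For the third, observe that
\[
\p_y\Phi=G\bigl(Y(z)-Y(z+\zeta)\bigr)-k_0(\sigma),\qquad Y(z)=X(s,\delta a(z)),
\]
is symmetric under the exchange of $z$ and $z+\zeta$. Symmetrizing and integrating by parts in $s$, we get
\begin{align*}
\langle f,\cK\p_sf\rangle_\mu&=\frac12\iint\mu(\xi)\mu(\xi+\eta)\,\p_y\Phi\;\p_s\bigl[f(z)f(z+\zeta)\bigr]\dd z\dd\zeta\\
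&=-\frac12\iint\mu(\xi)\mu(\xi+\eta)\Bigl(\frac{\mathrm d}{\mathrm ds}\p_y\Phi\Bigr)f(z)f(z+\zeta)\dd z\dd\zeta .
\end{align*}
The Cauchy--Schwarz inequality in $z$ and \eqref{eq:W} finish the proof of \eqref{eq:UK}.

Next apply $p:=|\alpha|+1$ derivatives $\p^\alpha\p_s$ to \eqref{eq:N}. The result is a finite linear combination of terms
\begin{equation}\label{eq:term}
\int\mu^{(q)}(\xi+\eta)\,\bigl(\p_s^i\p_\nu^j\p_y^l\Phi\bigr)\prod_{r=1}^j\p^{\beta_r}a(z)\prod_{r=1}^lD_\zeta\p^{\lambda_r}a(z)\dd\zeta,
\end{equation}
in which $|\beta_r|,|\lambda_r|\ge1$ and $q+i+\sum|\beta_r|+\sum|\lambda_r|=p$. For smooth $a$, each difference is $O(|\zeta|)$. By \eqref{eq:Phi} the integrands are then bounded by a multiple of $\cW$, which justifies differentiation under the integral. The same reasoning, for arbitrary derivatives, proves the final assertion of the proposition.

Exactly two terms contain a derivative of $a$ of order $p$. Their sum is
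\[
\int\mu(\xi+\eta)\bigl(\p_\nu\Phi\;\p_s\p^\alpha a+\p_y\Phi\;D_\zeta\p_s\p^\alpha a\bigr)\dd\zeta .
\]
Together with the leading term of $\p^\alpha\p_s[a\,v(s,\delta a)]$, they give the first two terms of \eqref{eq:para}.

Consider any other term \eqref{eq:term}. If $j=l=0$, it is bounded. Otherwise select a factor containing a derivative $\p^\lambda a$ of maximal order, so that $|\lambda|\le p-1$. All remaining factors have order at most $\lfloor p/2\rfloor\le m_*-1$. Thus each remaining undifferenced factor is bounded, and each remaining difference is bounded by $C|\zeta|$. At least $l-1$ differences remain, which cancels the power of $|\zeta|$ in \eqref{eq:Phi}. The term is therefore bounded pointwise by
\[
C\int\cW(\zeta)\,|\mu^{(q)}(\xi+\eta)|\bigl(|\p^\lambda a(z)|+|\p^\lambda a(z+\zeta)|\bigr)\dd\zeta .
\]
If $|\lambda|\le m-1$, its $L^2$ norm is at most $C\Norm a_{H^{m-1}}$. If $|\lambda|=m$, then $p=m+1$ and $q\le1$. In this case \eqref{eq:glaeser} supplies the weight $\sqrt{\mu(\xi+\eta)}$ for the second summand, and the norm $\Norm\cdot_\mu$ supplies $\sqrt{\mu(\xi)}$ for the first. Hence the weighted norm of the term is at most $C\Norm{\p^\lambda a}_\mu$.

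The lower order terms of $\p^\alpha\p_s[a\,v(s,\delta a)]$ are products with bounded coefficients and the same count of derivatives. They obey the same bounds. This proves \eqref{eq:Rlow} and \eqref{eq:Rtop}.
\end{proof}

\section{Uniform lifespan}\label{sec:uniform}

\subsection{The energy estimate}

For $m\ge10$, define
\[
E_m:=\sum_{|\alpha|=m}\Norm{\p^\alpha a}_\mu^2+\Norm{\tilde a}_{H^{m-1}}^2+\Norm{\bar a}_{H^{m-1}(\T)}^2 .
\]
Since $\int\mu=1$, Jensen's inequality gives
\begin{equation}\label{eq:equiv}
\Norm a_{H^{m-1}}^2+\Norm{\bar a}_{H^m(\T)}^2\le CE_m\le C'\Norm a_{H^m}^2 .
\end{equation}

\begin{proposition}\label{prop:energy}
Suppose that the profile of a front solution satisfies $\Norm a_{C^{m_*}}\le M$ and $\p_\xi a\ge M^{-1}$ on $[0,t_1]$. Then on this interval
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}E_m\le C(1+E_m),\qquad\min_\cA\p_\xi a(t)\ge\min_\cA\p_\xi a(0)-Ct.
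\end{equation}
\end{proposition}

\begin{proof}
\emph{Top order.} Let $|\alpha|=m$ and $b=\p^\alpha a$. By \eqref{eq:a} and \eqref{eq:para},
\[
\p_tb=c_\delta\p_sb-\p_s\p^\alpha(k_0*\bar a)+U\p_sb-\cK\p_sb+R_\alpha .
\]
Take the inner product with $b$ in $\langle\cdot,\cdot\rangle_\mu$. The first term contributes zero. The second term vanishes if $\alpha$ contains a $\xi$ derivative. Otherwise it contributes $-\int_\T\bar b\,\p_s(k_0*\bar b)\dd s$, which is zero because $k_0$ is even. An integration by parts in $s$, \eqref{eq:UK} and \eqref{eq:Rtop} bound the other contributions by $C(1+E_m)$.

\emph{Lower order.} Let $|\alpha|\le m-1$. Then $\Norm{\p_s\p^\alpha a}_\mu\le CE_m^{1/2}$. Hence \eqref{eq:UK}--\eqref{eq:Rlow} give $\Norm{\p^\alpha\p_s\cF}_\mu\le C(1+E_m^{1/2})$, and Jensen's inequality yields
\[
\Norm{\p_s\bar\cF}_{H^{m-1}(\T)}\le C(1+E_m^{1/2}).
\]
The operator $\p_s(c_\delta-k_0*)$ is a skew-adjoint Fourier multiplier. Thus the first equation in \eqref{eq:split} gives the required bound for the derivative of $\Norm{\bar a}_{H^{m-1}(\T)}^2$. The second equation gives
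\[
\p_t\p^\alpha\tilde a-(c_\delta+U)\p_s\p^\alpha\tilde a=U\p_s\p^\alpha\bar a-\cK\p_s\p^\alpha a+R_\alpha-\p^\alpha\p_s\bar\cF .
\]
By \eqref{eq:UK}, \eqref{eq:Rlow} and \eqref{eq:equiv}, the right side has unweighted $L^2$ norm at most $C(1+E_m^{1/2})$. We multiply by $\p^\alpha\tilde a$ and integrate by parts in $s$. There are no boundary terms, since there is no transport in $\xi$. This proves the first inequality in \eqref{eq:energy}.

Finally, $(\p_t-c_\delta\p_s)\p_\xi a=\p_s\p_\xi\cF$ is bounded by Proposition~\ref{prop:comm}. Integration along characteristics proves the second inequality.
\end{proof}

\subsection{Continuation}

Our bootstrap assumption is
\begin{equation}\label{eq:boot}
\Norm{a(t)}_{C^6}\le M,\qquad\p_\xi a(t)\ge M^{-1}.
\end{equation}
Note that $m_*=6$ when $m=10$.

\begin{proposition}\label{prop:cont}
A smooth solution that is a front at a time $t<T$ is a front solution for a short time afterwards. Suppose that $\theta$ is a front solution satisfying \eqref{eq:boot} on $[0,t_*)$, where $t_*\le T$. Then it is a front solution on $[0,t_*]$. For each $j$, the norm $\Norm{a(t)}_{C^j}$ is bounded there in terms of $M$ and finitely many derivatives of $a(0)$, independently of $\delta$ and $t_*$.
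\end{proposition}

\begin{proof}
The flow of a smooth solution carries the family of curves $\p\Omega_\xi$ by a smooth embedding of $\cA$. Lying in the open tube and being a graph transversal to $\p_nX$ are open conditions. The implicit function theorem gives the first assertion.

Under \eqref{eq:boot}, Proposition~\ref{prop:energy} and Gronwall's inequality bound $E_{10}$. If $E_m$ is bounded, then $a$ is bounded in $C^{m-3}$ by Sobolev embedding. Since $m-3\ge(m+1)_*$ for $m\ge10$, Proposition~\ref{prop:energy}, with a larger constant in place of $M$, then bounds $E_{m+1}$. Its proof uses the restriction on $\delta$ only through $\delta\le\frac12$ and $\delta\Norm a_\infty\le n_0/2$, and these are unchanged. Induction gives the bounds in $C^j$.

Now fix $\delta$. These bounds and $\p_\xi a\ge M^{-1}$ show that $\theta$ is bounded in $H^3(\R^2)$ on $[0,t_*)$. Thus $t_*<T_{\max}$ by Lemma~\ref{lem:local}. By \eqref{eq:a}, $\p_ta$ is bounded in every $C^j$, so $a(t)$ has a smooth limit at $t_*$ that satisfies \eqref{eq:boot}. The transported curves at time $t_*$ are the corresponding graphs. The implicit function theorem shows that the profile is smooth up to $t_*$.
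\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(i)}

Let $c:=\min\p_\xi A_0$. By \eqref{eq:equiv}, there is $K$ depending only on $F$ and $\Norm{A_0}_{H^{10}}$ such that, for small $\delta$,
\[
1+E_{10}(0)\le K,\qquad\p_\xi a_0^\delta\ge c/2 .
\]
Choose $M\ge\max\{1,8/c\}$ so large that $1+E_{10}\le2K$ implies $\Norm a_{C^6}\le M/2$. Let $C$ be the constant in \eqref{eq:energy} for this $M$ and $m=10$. Choose $T_0\in(0,T]$ with $e^{CT_0}\le2$ and $CT_0\le c/4$.

As long as \eqref{eq:boot} holds and $t\le T_0$, Proposition~\ref{prop:energy} gives
\[
\Norm{a(t)}_{C^6}\le M/2,\qquad\p_\xi a(t)\ge c/4\ge2/M.
\]
Both inequalities in \eqref{eq:boot} are thus strict. By Proposition~\ref{prop:cont} and continuity, $\theta_\delta$ is a front solution on $[0,T_0]$ with the stated bounds. \qed

\section{The sharp front limit}\label{sec:limit}

\subsection{Expansion of the nonlinear term}

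Define
\[
S(s,\sigma):=G\bigl(\gamma(s)-\gamma(s+\sigma)\bigr)-\frac1{2\pi\ell|\sigma|}.
\]
We have $|\gamma(s+\sigma)-\gamma(s)|=|\sigma|\,w(s,\sigma)$, with $w$ smooth and positive and $w(s,0)=\ell$. Hence $S$ and all its derivatives in $s$ and $t$ are bounded. Also $S(s,\sigma)=S(s+\sigma,-\sigma)$. Put
\[
\cS f(s):=\int S(s,\sigma)f(s+\sigma)\dd\sigma,\qquad V(s,t):=v(s,0,t)+\int S(s,\sigma)\dd\sigma .
\]

\begin{lemma}\label{lem:expansion}
Uniformly over $t\in[0,T]$ and smooth profiles satisfying \eqref{eq:boot},
\begin{equation}\label{eq:expansion}
\cF[a]=Va-\cS\bar a+\cB[a]+e,\qquad\Norm e_\infty+\Norm{\p_se}_\infty\to0\quad\text{as }\delta\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Clearly $a\,v(s,\delta a)=a\,v(s,0)+O(\delta)$. Write $\cN=\cN_1+\cN_2$, according to the splitting $k-k_0=(k-k_\flat)+(k_\flat-k_0)$.

Fix $\epsilon>0$. For $|\sigma|\ge\epsilon$ we have $|k-k_\flat-S|\le C_\epsilon\delta$. For $|\sigma|\le\epsilon$, \eqref{eq:kflat} gives $|k-k_\flat-S|\le C+C\delta^{1/2}|\sigma y|^{-1/2}$. Therefore
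\[
\cN_1=\int\mu(\xi+\eta)\,S\,D_\zeta a\dd\zeta+O\bigl(C_\epsilon\delta+\epsilon+\delta^{1/2}\bigr)=\cS\bar a-a\int S\dd\sigma+o(1).
\]

In $\cN_2$, replace the upper limit $D_\zeta a$ of the $y$ integral by $y_0:=a(s,\xi+\eta)-a(s,\xi)$. The two limits differ by at most $M|\sigma|$, and $|k_\flat-k_0|\le C\delta/(|\sigma|\rho_1)$. The error is thus at most
\[
C\int\frac\delta{\rho_1}\dd\sigma=O(\delta|\log\delta|).
\]
Since $y_0$ does not depend on $\sigma$, we may integrate in $\sigma$ first. By \eqref{eq:arsinh}, for bounded $y\neq0$,
\[
\int(k_\flat-k_0)\dd\sigma=-\frac{\log|y|}{\pi\ell}+O(\delta^2).
\]
As $\int_0^{y_0}\log|y|\dd y=\phi(y_0)$, we obtain $\cN_2=-\cB[a]+o(1)$. Hence $\Norm e_\infty\to0$.

By Proposition~\ref{prop:comm}, $\p_s^2\cF$ is bounded. So is $\p_s^2\cB[a]$, because $|y_0|$ is comparable to $|\eta|$ and $|\p_sy_0|+|\p_s^2y_0|\le C|\eta|$. Thus $\p_s^2e$ is bounded, and interpolation gives $\Norm{\p_se}_\infty\to0$.
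\end{proof}

\subsection{The limit equation}

\begin{lemma}\label{lem:unique}
Two regular solutions of \eqref{eq:limit} on $[0,t_1]$ with the same initial datum coincide.
\end{lemma}

\begin{proof}
Let the solutions be $A^0$ and $A^1$. Put $B=A^1-A^0$ and $A^\vartheta=A^0+\vartheta B$, and define
\[
L(s,\xi,\xi'):=\int_0^1\log\bigl|A^\vartheta(s,\xi')-A^\vartheta(s,\xi)\bigr|\dd\vartheta,\qquad H(s,\xi,\xi'):=B(s,\xi')-B(s,\xi).
\]
The kernel $L$ is symmetric in $(\xi,\xi')$. Since $\p_\xi A^\vartheta$ is bounded below, $\p_sL$ is bounded. Also
\[
\cB[A^1]-\cB[A^0]=\frac1{\pi\ell}\int_ILH\,\mu(\xi')\dd\xi'.
\]
Symmetrizing in $(\xi,\xi')$ and integrating by parts in $s$, we find
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\Norm B_\mu^2&=-\frac1{\pi\ell}\iiint H\,\p_s(LH)\,\mu(\xi)\mu(\xi')\dd s\dd\xi\dd\xi'\\
&=-\frac1{2\pi\ell}\iiint(\p_sL)H^2\,\mu(\xi)\mu(\xi')\dd s\dd\xi\dd\xi'\le C\Norm B_\mu^2 .
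\end{align*}
Hence $\Norm B_\mu=0$. As $\mu>0$ on $(-1,1)$, continuity gives $B=0$.
\end{proof}

Let $\langle V\rangle(t)$ be the average of $V$ over $\T$. Set $V^\circ:=V-\langle V\rangle$ and
\begin{equation}\label{eq:shift}
\tau_\delta(t):=\int_0^t\bigl(c_\delta+\langle V\rangle\bigr)\dd t'.
\end{equation}

\begin{proposition}\label{prop:compact}
Let $a_0^\delta\to A_0$ in $C^\infty(\cA)$, with $\bar A_0=0$. Suppose that $\theta_\delta$ is a front solution satisfying \eqref{eq:boot} on $[0,t_\delta]$, where $t_\delta\le T$ and $M$ is fixed. Define
\[
A_\delta(s,\xi,t):=\tilde a^\delta(s-\tau_\delta(t),\xi,t)\quad(t\le t_\delta),\qquad A_\delta(t):=A_\delta(t_\delta)\quad(t_\delta\le t\le T).
\]
Then $\sup_{t\le t_\delta}\Norm{\bar a^\delta}_{C^j(\T)}\to0$ for every $j$. Every sequence $\delta\to0$ has a subsequence along which $t_\delta\to t_*$ and $A_\delta\to A^*$ in $C([0,T];C^j(\cA))$ for every $j$. The limit is a regular solution of \eqref{eq:limit} on $[0,t_*]$ with $A^*(0)=A_0$, and it is constant in time on $[t_*,T]$.
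\end{proposition}

\begin{proof}
By Proposition~\ref{prop:cont}, $a=a^\delta$ is bounded in every $C^j$, uniformly in $\delta$. Since $\phi$ is odd, $\cB[a]$ has zero $\mu$-average. Also $\cB[a]=\cB[\tilde a]$. Inserting \eqref{eq:expansion} into \eqref{eq:split} therefore gives
\begin{align}
\p_t\bar a&=\p_s\bigl(c_\delta\bar a-k_0*\bar a+V\bar a-\cS\bar a\bigr)+o(1),\label{eq:mean}\\
\p_tA_\delta&=\p_s\bigl(V^\circ(s-\tau_\delta(t),t)\,A_\delta+\cB[A_\delta]\bigr)+o(1),\label{eq:Adelta}
\end{align}
where the errors are uniform on $[0,t_\delta]$.

The symmetry of $S$ implies
\[
\int_\T f\,\p_s\cS f\dd s=\frac12\iint(\p_sS)(s,\sigma)\,f(s)f(s+\sigma)\dd s\dd\sigma .
\]
Thus \eqref{eq:mean} gives $\frac{\mathrm d}{\mathrm dt}\Norm{\bar a}_{L^2(\T)}^2\le C\Norm{\bar a}_{L^2(\T)}^2+o(1)$. Since $\bar a(0)\to0$, Gronwall's inequality and interpolation prove the first assertion.

By \eqref{eq:split}, $\p_tA_\delta$ is a translate of $\p_s(\cF-\bar\cF-\langle V\rangle\tilde a)$ for $t<t_\delta$. It is bounded in every $C^j$ by Proposition~\ref{prop:comm}. The Arzel\`a--Ascoli theorem gives the convergent subsequence. The limit satisfies $\p_\xi A^*\ge M^{-1}$ and $A^*(0)=A_0$, and it is constant on $[t_*,T]$.

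It remains to show that the term containing $V^\circ$ averages out. Write $V^\circ=\p_sZ$, with $Z$ smooth on $\T\times[0,T]$. Then
\[
V^\circ(s-\tau_\delta,t)=\frac1{\tau_\delta'}\Bigl((\p_tZ)(s-\tau_\delta,t)-\frac{\mathrm d}{\mathrm dt}\bigl[Z(s-\tau_\delta,t)\bigr]\Bigr).
\]
By \eqref{eq:arsinh}, $\tau_\delta'\ge|\log\delta|/C$ and $|\tau_\delta''|\le C|\log\delta|$ for small $\delta$. As $\p_tA_\delta$ is bounded, an integration by parts in time gives
\[
\Bigl|\int_0^tV^\circ(s-\tau_\delta(t'),t')\,A_\delta(s,\xi,t')\dd t'\Bigr|\le\frac C{|\log\delta|},\qquad t\le t_\delta .
\]
Integrate \eqref{eq:Adelta} in time and pass to the limit in distributions on $\cA$. We obtain
\[
A^*(t)=A_0+\int_0^t\p_s\cB[A^*]\dd t',\qquad t\le t_*.
\]
Since $A^*$ is Lipschitz in time with values in every $C^j$, this identity shows that it is regular. Indeed, the right side has a time derivative that is continuous in $C^0$ and bounded in every $C^j$, hence continuous in every $C^j$.
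\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(ii)}

The existence of $A$ on $[0,T_0]$ follows from part (i) and Proposition~\ref{prop:compact} with $t_\delta=T_0$. Uniqueness is Lemma~\ref{lem:unique}.

Now let $A$ be regular on $[0,T_1]$. Choose $M\ge1$ so that
\[
\Norm{A(t)}_{C^6}\le M/2,\qquad\p_\xi A(t)\ge2/M,\qquad0\le t\le T_1 .
\]
Let $t_\delta$ be the supremum of the times $t\le T_1$ such that $\theta_\delta$ is a front solution satisfying \eqref{eq:boot} on $[0,t]$. For small $\delta$, Proposition~\ref{prop:cont} shows that $t_\delta>0$ and that the supremum is attained. It also shows that, if $t_\delta<T_1$, one of the bounds in \eqref{eq:boot} is saturated at time $t_\delta$.

By Lemma~\ref{lem:unique}, every limit $A^*$ in Proposition~\ref{prop:compact} equals $A(\min\{t,t_*\})$. Since $t_\delta\to t_*$ along the subsequence, and since every sequence has such a subsequence, we conclude that
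\[
\sup_{t\le t_\delta}\Norm{a^\delta(s-\tau_\delta(t),\xi,t)-A(s,\xi,t)}_{C^j}\to0\qquad\text{for every }j.
\]
The bounds in \eqref{eq:boot} are invariant under translation in $s$. They are therefore strict at $t_\delta$ when $\delta$ is small. Hence $t_\delta=T_1$, and \eqref{eq:convergence} follows. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

For small $\delta$, \eqref{eq:X} shows that $F(d_0/\delta)$ is the front with profile
\[
a_0^\delta(s,\xi)=\ell(0)\bigl(\xi-\tfrac12\delta\,\kappa(s,0)\,\xi^2\bigr).
\]
These profiles converge to $A_0=\ell(0)\xi$, and $\bar A_0=0$ by \eqref{eq:F}. Since $A_0$ does not depend on $s$, it is a stationary regular solution of \eqref{eq:limit} on $[0,T]$. By Theorem~\ref{thm:general}(ii), $\theta_\delta$ is a front solution on $[0,T]$ for small $\delta$, and
\[
\sup_{0\le t\le T}\Norm{a^\delta(t)-\ell(0)\xi}_{C^j}\to0\qquad\text{for every }j .
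\]
In particular $a^\delta$ is bounded, so $\theta_\delta=\mathbf 1_{\Omega(t)}$ where $|d_t|\ge C\delta$.

Fix $j\ge1$. Extend $a^\delta-\ell(0)\xi$ to $\T\times\R$ by a bounded extension operator on $C^j$. For small $\delta$, the map $\xi\mapsto a^\delta(s,\xi,t)$ is then an increasing diffeomorphism of $\R$. Its inverse $q^\delta(s,\nu,t)$ satisfies $q^\delta-\nu/\ell(0)\to0$ in $C^j(\T\times\R)$, uniformly in $t$. By \eqref{eq:front},
\[
\theta_\delta\bigl(X(s,\delta\nu,t),t\bigr)=F\bigl(q^\delta(s,\nu,t)\bigr).
\]
The point $\gamma+\delta rN$ corresponds to $\nu=\ell(t)(r-\frac12\delta\kappa r^2)$. This proves \eqref{eq:main}. Taking $j=1$ and $R$ large gives
\[
\delta\Norm{\nabla\theta_\delta(t)}_\infty\to\Norm{F'}_\infty\,\ell(t)/\ell(0)
\]
uniformly in $t$, which proves the last assertion. \qed

\appendix
\section{The stream function of a domain on its boundary}\label{app}

\begin{lemma}\label{lem:boundary}
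Let $\Gamma:\T\to\R^2$ be a smooth counterclockwise embedding that encloses $D$ and depends smoothly on finitely many parameters. Then $\psi[D](\Gamma(s))$ is smooth in $s$ and in the parameters, and
\begin{equation}\label{eq:boundary}
\p_s\bigl[\psi[D](\Gamma(s))\bigr]=\int_\T G\bigl(\Gamma(s)-\Gamma(s')\bigr)\,\p_s\Gamma(s)^\perp\cdot\bigl(\p_s\Gamma(s)-\p_s\Gamma(s')\bigr)\dd s'.
\end{equation}
\end{lemma}

\begin{proof}
The bounded vector field $x'\mapsto(x'-x)/|x'-x|$ has divergence $|x'-x|^{-1}$. Write $\Gamma(s+\sigma)-\Gamma(s)=\sigma\,\omega(s,\sigma)$, where $\omega$ is smooth and nonzero for $|\sigma|\le\pi$. The divergence theorem gives
\[
\psi[D](\Gamma(s))=\frac1{2\pi}\int_{-\pi}^\pi\operatorname{sgn}(\sigma)\,\frac{\omega(s,\sigma)\times\p_s\Gamma(s+\sigma)}{|\omega(s,\sigma)|}\dd\sigma .
\]
This proves smoothness.

Away from the curve,
\[
\nabla\psi[D](x)=\int_\T G\bigl(x-\Gamma(s')\bigr)\,\p_s\Gamma(s')^\perp\dd s'.
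\]
Let $N$ and $\kappa$ be the inward normal and the curvature of $\Gamma$, and put $\Gamma_r=\Gamma+rN$ for small $r\ne0$. Then $\p_s\Gamma_r=(1-\kappa r)\p_s\Gamma$, so
\[
\p_s\bigl[\psi[D](\Gamma_r(s))\bigr]=(1-\kappa r)\int_\T G\bigl(\Gamma_r(s)-\Gamma(s')\bigr)\,\p_s\Gamma(s)^\perp\cdot\bigl(\p_s\Gamma(s)-\p_s\Gamma(s')\bigr)\dd s'.
\]
The integrand is bounded uniformly in $r$, and $\psi[D]$ is continuous. Letting $r\to0$ gives \eqref{eq:boundary}.
\end{proof}

\end{document}
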